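# The Exact Risk of Matrix Completion with Noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** A low-rank matrix can be estimated from a small number of noisy entries, but when the sample size is comparable to the number of unknowns, existing theory gives the error only up to constants or logarithms. This paper determines the error exactly. For a matrix with random singular vectors, any sublinear rank and bounded signal-to-noise ratio, we show that the smallest mean squared error of any estimator is asymptotically the solution of an explicit scalar equation. We also show that a polynomial-time algorithm, which knows neither the rank nor the singular values, comes arbitrarily close to it. In particular, a matrix with df degrees of freedom can be estimated from $m>\mathrm{df}$ entries with noise variance $\sigma^2$ to an error of $\sigma^2\mathrm{df}/(m-\mathrm{df})$ per entry, and no smaller bound holds for all spectra. For products of Gaussian matrices, the result proves a prediction from statistical physics at sublinear rank.

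## I. Introduction

Suppose that a large data matrix has low rank, and that we see a small random fraction of its entries, each blurred by noise. How well can the matrix be estimated? And can the best estimate be computed?

Candès and Plan [1] raised the first question by means of an oracle. An $n_1\times n_2$ matrix of rank $r$ has $\mathrm{df}=r(n_1+n_2-r)$ degrees of freedom. If an oracle revealed the tangent space to the rank-$r$ matrices at the unknown matrix, one could fit $m$ noisy entries by least squares, with a mean squared error per entry of about $\sigma^2\mathrm{df}/m$. Their guarantee for nuclear-norm minimization missed the oracle by a dimensional factor. In their experiments, the root mean squared error missed it by a factor of about 1.68.

Much has been proved since, but the true value of the error has remained unknown where it matters most. When entries are expensive, one works with $m$ equal to a small multiple of df, and a bound with an unspecified constant says nothing there. Often the spectrum decays gradually, and only some of the factors can be estimated at all.

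This paper answers both questions for matrices with random singular vectors. The answer is that completing a matrix from a fraction $p$ of its entries is as hard as denoising the whole matrix at noise variance $(\sigma^2+\mathcal R)/p$, where $\mathcal R$ is the completion error itself.

Section II reviews earlier work. Section III states the theorem, and Section IV proves it. Section V returns to the oracle, and Section VI ends with a short discussion.

We write $\|X\|$, $\|X\|_F$ and $\|X\|_*$ for the spectral, Frobenius and nuclear norms, $X^+$ for the pseudoinverse, and $|x|$ for the Euclidean length. The rows of $U,V,X$ are $u_i,v_j,x_j$, and $U_I$ consists of the rows of $U$ indexed by $I$. The letters $c,C$ denote positive constants.

## II. Matrix Completion up to Constants

Without noise, nuclear-norm minimization recovers an incoherent $n\times n$ matrix exactly [2], [3]. The optimal order $\mu nr\log n$ of the sample size at coherence $\mu$ was reached recently [4], [5].

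With noise, Keshavan, Montanari and Oh [6] obtained the oracle's order of error for well-conditioned matrices and large enough samples. Penalized estimators achieve an error of order $(\sigma^2+\max M_{ij}^2)\,nr\log n/m$ [7], [8]. Chen et al. [9] obtained the oracle's order for the nuclear norm, given about $nr^2$ entries times logarithmic factors. None of these results identifies the error when $m/\mathrm{df}$ is bounded.

### A. Denoising, and a prediction

More is known when every entry is observed. Put $n=\sqrt{n_1n_2}$, suppose $\sqrt{n_2/n_1}\to\beta$, and define
$$
q_1(x)=\frac{(x^2-1)_+}{x(x+1/\beta)},\qquad q_2(x)=\frac{(x^2-1)_+}{x(x+\beta)},\qquad \psi=1-q_1q_2,
\tag{2.1}
$$
with $\psi(0)=1$. Let the rank be fixed, and consider a squared singular value equal to $xn$ times the noise variance. The empirical singular vectors have squared correlations $q_1(x)$ and $q_2(x)$ with the true ones [10]. Optimal shrinkage then loses a fraction $\psi(x)$ of the energy of that component [11]. See [12] for Bayes risks in such models, and [13] for spectral thresholds in sparse completion at fixed rank.

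We will use the following property:
$$
x\psi(x)\ \text{ increases from }0\text{ to }\beta+1/\beta. \tag{2.2}
$$
Indeed, by symmetry we may take $\beta\ge1$, and for $x\ge1$ we have $x\psi(x)=(\beta x+1)/(x+\beta)+q_1(x)/\beta$.

For completion with growing rank, the available exact results are predictions. Kabashima et al. [14] used the replica method to study products of Gaussian matrices with rank proportional to the dimension. They conjectured a formula for the optimal error, and that an efficient algorithm attains it; see also [15]. Romanov and Gavish [16] gave related empirical evidence for dense random measurements. Rigorous information-theoretic formulas for dense measurements appear in [17].

## III. Optimal Matrix Completion

Each position belongs to $\Omega$ independently with probability $p$, and we observe
$$
Y_{ij}=M_{ij}+\sigma Z_{ij},\qquad (i,j)\in\Omega,
$$
where $Z$ is a standard Gaussian matrix. Put $m=pn^2$ and $d=pn$. The matrix follows the random orthogonal model of [2], which we write as
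$$
M=d^{-1/2}\,U\Sigma V^\top,\qquad \Sigma=\operatorname{diag}(s_1,\dots,s_r).
$$
Here $\bar U=U/\sqrt{n_1}$ and $\bar V=V/\sqrt{n_2}$ are independent, uniformly distributed matrices with orthonormal columns. The singular values $s_l\sqrt{n/p}$ are arbitrary, subject to
$$
\|M\|_F\le\kappa n,\qquad \|M\|\le\kappa\sqrt{n/p}. \tag{3.1}
$$
These conditions bound the signal-to-noise ratio, per entry and in the spectral norm, by a constant that can be as large as we like. The singular values have no lower bound, and df may exceed $m$.

The *risk* of an estimator is $n^{-2}\mathbb E\|\hat M-M\|_F^2$. Let $\mathcal R\ge0$ solve
$$
\mathcal R=\frac1d\sum_{l=1}^r s_l^2\;\psi\Big(\frac{s_l^2}{\sigma^2+\mathcal R}\Big). \tag{3.2}
$$
To see that the solution exists and is unique, add $\sigma^2$ to both sides and divide by $\sigma^2+\mathcal R$. By (2.2), the right side then decreases strictly to zero from a value of at least one.

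**Theorem 1.** *Fix $\beta,\sigma,\kappa>0$. Let $n\to\infty$ with $\sqrt{n_2/n_1}\to\beta$, $r=o(n)$, $p\to0$ and $pn/\log n\to\infty$. The following hold uniformly over all singular values obeying (3.1).*

*(a) The smallest risk of any estimator, even one that knows the singular values, is $\mathcal R+o(1)$.*

*(b) For every $\eta>0$, there is a randomized algorithm using $O(n^4)$ operations whose risk is at most $\mathcal R+\eta$ for large $n$. It is given $p,\beta,\sigma,\kappa$, but not the rank or the singular values.*

We count a singular value decomposition as $O(n^3)$ operations. The constant in the running time depends on $\eta,\beta,\sigma,\kappa$.

Equation (3.2) has a simple reading. Filling the missing entries with zeros turns the signal into extra noise, of variance $\|M\|_F^2/(pn^2)$. The theorem says that only the part of the signal that cannot be estimated has to act as noise. The factors with $s_l^2>\sigma^2+\mathcal R$ are partly recovered, and the others are lost.

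The algorithm is a form of alternating ridge regression. Analyses of such methods often draw new entries for every iteration [18], which wastes a constant factor. We instead estimate each small group of rows from column estimates computed *without that group*, and apply the same rule recursively. Every iteration then uses almost all the data, yet each regression has a design that is independent of its row. A second device finds new factors as the error decreases. It amplifies them by a large constant and isolates them with a few reserved entries. The lower bound follows by integrating the algorithm's error over the sample size.

Several ingredients have precedents. The recursion combines cross-fitting [19] with an idea close to the color-coded walks of Hopkins and Steurer [20]. The replacement of a sampled design by a Gaussian one follows Yaskov [21]. Proving an algorithm optimal by integrating its error appears in Deshpande and Montanari [22], and information increments in the sample size are used by Reeves and Pfister [23].

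## IV. Proof of Theorem 1

### A. Conventions

Passing to subsequences, assume that $\nu_n=d^{-1}\sum_l s_l^2\delta_{s_l}$ converges weakly to a measure $\nu$ on $[0,\kappa]$. Algorithms may depend on $\nu$ until Section IV-G, which removes this dependence.

We keep $d$ as the normalization of $M$, but sample at rate $p=\alpha d/n$ for a constant $\alpha>0$. The theorem is the case $\alpha=1$. Put $\alpha_1=\alpha\beta$ and $\alpha_2=\alpha/\beta$. For $a\ge0$, let $\tau_a(\alpha)$ be the unique solution of
$$
\tau=\sigma^2+\nu[0,a]+\int_{s>a}\psi(\alpha s^2/\tau)\,d\nu, \tag{4.1}
$$
and write $\tau(\alpha)=\tau_0(\alpha)$. Then $\mathcal R\to\tau(1)-\sigma^2$.

By adding zero singular values, assume $d\ll r\ll n$. Matrices are padded with zero rows or columns when needed. Every statement below also holds with rows and columns exchanged and $\alpha_1$ replaced by $\alpha_2$.

Let $\Omega_i$ be the set of observed positions in row $i$, and put $\ell(x)=x\log(2+1/x)$. The following hold with probability $1-n^{-\omega(1)}$.

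- **F1.** Uniformly in $j$, $|\Sigma v_j|^2=\operatorname{tr}\Sigma^2+o(d)$. Also $\|Z\|\le C\sqrt n$, and the entries of $M$ and $Y$ are bounded by $\log n$.
- **F2.** $\sum_i c_iY_{ij}^2\le Cn\,\ell(k/n)$ for all $j$, all $k\ge d$, and all $c_i\in[0,1]$ with $\sum_i c_i\le k$.
- **F3.** For all $i$, $|\Omega_i|=(\alpha_1+o(1))d$ and $\|V_{\Omega_i}\Sigma\|\le C\sqrt d$.
- **F4.** For a fixed set $I$ of at least $cn$ rows, $\|U_I^\top U_I/|I|-\mathrm{Id}\|=o(1)$.

These follow from standard Gaussian bounds and union bounds, on writing a random frame as $G(G^\top G)^{-1/2}$. For F2, note that each column of $M$ is uniform on a sphere of radius $O(\sqrt n)$. All our quantities have polynomially bounded moments, so we may ignore the failure events.

A *task* specifies an output and a nonnegative error.

**Definition 2.** A task is *attainable at $\alpha$* if, for every tolerance $\delta>0$, there are $\theta\in(0,\delta)$ and an $O(n^4)$ algorithm with the following property. Take any sequence with $\nu_n\to\nu$ and any fixed block $I\times J$ with $|I|\ge(1-\theta)n_1$ and $|J|\ge(1-\theta)n_2$. Given only a sample of rate $(1-\theta)p$ from that block, the algorithm has expected error at most $\delta$ for large $n$.

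We can always decrease $\theta$ or increase $\alpha$ by discarding entries. We can also split a Bernoulli sample into independent ones whose rates add up to at most its own.

When we deduce one task from another, we first let $n\to\infty$ and then let the given task's tolerance $\delta$ tend to zero. The symbol $o(\cdot)$ refers to this double limit, and holds in expectation for random quantities. Constants do not depend on $\delta$ unless we say so. We write
$$
A\approx B\quad\text{if}\quad \mathbb E\|A-B\|_F^2=o(d).
$$
For matrices of bounded norm, a nuclear distance of $o(d)$ implies $\approx$. For matrices of rank $O(d)$, the converse holds. Finally, the Powers–Størmer inequality [24], $\|A^{1/2}-B^{1/2}\|_F^2\le\|A-B\|_*$ for $A,B\succeq0$, gives
$$
\min_{O\text{ orthogonal}}\|AO-B\|_F^2\le\|AA^\top-BB^\top\|_* \tag{4.2}
$$
for any two matrices of the same size.

### B. Regular families

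Let $\Gamma\succeq0$ have dimension at most $3r$, with $\|\Gamma\|\le C$ and $\operatorname{tr}\Gamma\le Cd$. For vectors $(\xi_j)_{j\in J}$, put
$$
\operatorname{dev}=\sup_{\|A\|\le1}\ \frac1{d|J|}\sum_{j\in J}\big|\xi_j^\top A\xi_j-\operatorname{tr}A\Gamma\big| .
$$
The family is *regular with covariance $\Gamma$* if $\operatorname{dev}=o(1)$. Its empirical second moment is then within $o(d)$ of $\Gamma$ in nuclear norm.

Regularity is preserved by bounded linear maps and by perturbations of total squared length $o(d|J|)$. It is also preserved by unions, however dependent the pieces are, because the deviation of a union is at most the weighted average of the deviations.

**Lemma 3.** *Let $I'$ be a fixed set of at least $cn$ rows, where $c$ may depend on $\delta$.*

*(i) Suppose the vectors $(\xi_i)_{i\in I'}$ are independent given a $\sigma$-field $\mathcal F$, and*
$$
\sup_{\|A\|\le1}\frac1{|I'|}\sum_i\mathbb E\big[\,|\xi_i^\top A\xi_i-\operatorname{tr}A\Gamma|\ \big|\ \mathcal F\big]=o(d).
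$$
*Then they are regular with covariance $\Gamma$.*

*(ii) Let $\mathcal F$ be generated by $V$ and all the randomness outside the rows $I'$. Let $\xi_i=\Phi_i\binom{u_i}{z_i}$, where the $z_i$ are independent standard Gaussian vectors. Given $\mathcal F$, let the $\Phi_i$ be independent copies of a matrix $\Phi$, independent of all $(u_i,z_i)$. Suppose $\Phi\approx\Phi_0$, where*
$$
\mathbb E\|\Phi_0\Phi_0^\top\|_F=o(d),\qquad \sup_{\|A\|\le1}\mathbb E\big[\,|\operatorname{tr}A(\Phi_0\Phi_0^\top-\Gamma)|\ \big|\ \mathcal F\big]=o(d). \tag{4.3}
$$
*Then $(\xi_i)$ is regular with covariance $\Gamma$.*

**Proof.** (i) Replace $\xi_i$ by zero when $|\xi_i|^2>\operatorname{tr}\Gamma+d$. The hypothesis with $A=\mathrm{Id}$ shows that this perturbation is negligible. By symmetrization and contraction [25], moving the supremum inside the expectation costs at most
$$
\frac C{d|I'|}\,\mathbb E\Big\|\sum_i\varepsilon_i(\xi_i\xi_i^\top-\Gamma)\Big\|_*\le C\sqrt{r/|I'|}=o(1).
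$$
Here the $\varepsilon_i$ are random signs, and we used $\|\cdot\|_*\le\sqrt{3r}\,\|\cdot\|_F$.

(ii) Given $\mathcal F$, the law of $U_{I'}$ is invariant under left rotations, and $U_{I'}^\top U_{I'}$ is determined. Hence
$$
U_{I'}=G(G^\top G)^{-1/2}(U_{I'}^\top U_{I'})^{1/2}
$$
with $G$ standard Gaussian and independent of $\mathcal F$. By F4, $\|U_{I'}-G\|^2=o(|I'|)$. Averaging over the $\Phi_i$, replacing $U_{I'}$ by $G$ changes the family by total squared length at most
$$
\|U_{I'}-G\|^2\,\mathbb E\big[\|\Phi\|_F^2\,\big|\,\mathcal F\big]=o(d|I'|).
$$
We may likewise replace $\Phi$ by $\Phi_0$. The vectors are now conditionally independent. Given its matrix $\Phi_0$, the form $\xi_i^\top A\xi_i$ has mean $\operatorname{tr}A\Phi_0\Phi_0^\top$ and variance at most $2\|\Phi_0\Phi_0^\top\|_F^2$. Apply (i). ∎

### C. Fresh samples

On a block $I\times J$, put $\bar M=\bar U_I\Sigma\bar V_J^\top$. By F4, $\bar M\approx\bar U\Sigma\bar V^\top$. A *fresh copy* of rate $\theta p$ is obtained from an independent sample of that rate in the block. It is the matrix $\tilde M$ equal to $\sqrt d\,Y_{ij}/(n\theta p)$ on the sample and to zero elsewhere.

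Suppose that $A,B$ do not depend on that sample, that $\|A\|\le1$, and that $\|A\|_F^2\le k$ with $k\ge d$. Then, given $Y,A,B$,
$$
\mathbb E\|A^\top(\tilde M-\bar M)B\|_F^2\le C\theta^{-1}\ell(k/n)\,\|B\|_F^2. \tag{4.4}
$$
Indeed, the variance is at most $(\alpha\theta n)^{-1}\sum_{ij}Y_{ij}^2|a_i|^2|b_j|^2$, which F2 controls. The bias is a block of $\sigma\sqrt d\,Z/n$, whose squared norm is $O(d/n)$.

Expand a product of independent fresh copies by telescoping from the left, and apply (4.4) to each term. This shows that for a fixed polynomial $f$, and for $X$ with $O(d)$ orthonormal columns,
$$
X^\top f(\bar M^\top\bar M)X\ \text{ can be estimated up to }\approx\text{ at any fixed positive rate.} \tag{4.5}
$$
The error in (4.5) is $o(d)$ as $n\to\infty$, so the constants in it may depend on $\delta$.

The next lemma shrinks a subspace of small linear dimension to one of dimension $O(d)$, with little loss of signal.

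**Lemma 4.** *Let $A=\bar M\bar M^\top$, and let $P$ be a known projector of rank at most $2\gamma n$, with $\gamma$ small. From fresh samples of total rate $C\gamma^{1/4}p$, one can compute a projector $P'\preceq P$ of rank at most $d/\gamma$ with*
$$
\mathbb E\|(P-P')A(P-P')\|_F^2\le C\gamma^{1/5}d.
$$

**Proof.** Start from $P_0=P$. While $P_j$ has rank $k>d/\gamma$, take two fresh copies with $\theta=(k/n)^{1/4}$ and form
$$
\hat A=P_j\tilde M\tilde M'^\top P_j=P_jAP_j+E.
$$
Let $P_{j+1}\preceq P_j$ project onto the top $\lfloor k/2\rfloor$ left singular vectors of $\hat A$, and put $\Delta_j=P_j-P_{j+1}$.

Since $E=P_j(\tilde M-\bar M)\tilde M'^\top P_j+P_j\bar M(\tilde M'-\bar M)^\top P_j$, (4.4) gives
$$
\mathbb E\|EB\|_F^2\le C\theta^{-2}\ell(k/n)\|B\|_F^2
$$
for fixed $B$. Moreover $\|\Delta_j\hat A\|\le\sqrt{2/k}\,(\|A\|_F+\|EP_j\|_F)$, and
$$
\|\Delta_jAP_j\|_F^2=\langle\Delta_jAP_j,\hat A-E\rangle\le\|A\|_*\|\Delta_j\hat A\|+\|\bar M\|_F\|EP_j\bar M\|_F .
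$$
Because $\|A\|_*=\|\bar M\|_F^2\le Cd$, the expectation of this quantity is at most
$$
Cd\big(\sqrt{d/k}+\theta^{-1}\ell(k/n)^{1/2}\big).
$$
Sum over the geometrically decreasing values of $k$, and use $\|(P-P')A(P-P')\|_F^2\le2\sum_j\|\Delta_jAP_j\|_F^2$. ∎

### D. One regression step

A *threshold* is a number $a>0$ that is not an atom of $\nu$. Let $\Pi_a$ project onto the coordinates with $s_l>a$. Its rank is at most $r_a=\lfloor\kappa^2d/a^2\rfloor$. A *profile above $a$* is a function $q$ that vanishes on $[0,a]$ and, on $(a,\kappa]$, is continuous with values in some interval $[c,1-c]$. Put $Q=q(\Sigma)$ and
$$
\Gamma(q,\mu,\rho)=\begin{pmatrix}\Sigma^2&\Sigma^2Q&\Sigma\mu\\ \Sigma^2Q&\Sigma^2Q&0\\ \Sigma\mu&0&\rho\end{pmatrix}.
$$
Here $\mu,\rho$ are bounded diagonal matrices of rank $O(d)$, with $\mu\Pi_a=0$ and $\rho\succeq\mu^2$.

The task *$q$ on the columns* is to output a matrix $X$ with rows indexed by $J$, at most $r_a$ nonzero columns, and $\|X\|\le\kappa\sqrt{n_2}$. Its error is the deviation of $(\Sigma v_j,x_j)_{j\in J}$ from the upper left $2\times2$ block of $\Gamma$, minimized over rotations $X\mapsto XO$. The algorithm need not know the rotation.

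In the extended task $(q,\mu,\rho)$, the algorithm also outputs a matrix $W$ whose columns are indexed by $[n_2]$ and vanish outside $J$. We test $W$ on a matrix $F_0$ unknown to the algorithm, which is either $V$ times a diagonal matrix or an independent Gaussian matrix. With $w_j$ the rows of $WF_0$, the error is the deviation of $(\Sigma v_j,x_j,w_j)$ from $\Gamma(q,\mu,\rho)$.

The tasks *on the rows* are defined in the same way, with the rows of $X$ and $W$ indexed by $I$.

Different groups of rows will be estimated in different coordinate systems. We first show how to merge them.

**Lemma 5.** *Split $I$ into fixed, nearly equal groups $I_1,\dots,I_K$, where $K$ may depend on $\delta$. For each $k$, suppose we know a matrix $F_k$ with at most $r_a$ nonzero columns such that, after a rotation of $F_k$, the family $(\Sigma u_i,f_i)_{i\in I_k}$ is regular with covariance $\left(\begin{smallmatrix}\Sigma^2&H\\H&T\end{smallmatrix}\right)$. Suppose $H,T$ are diagonal and $c\Pi_a\preceq T\preceq C\Pi_a$. Then two fresh copies suffice to compute $X$, with at most $r_a$ nonzero columns and $\|X\|\le\kappa\sqrt{n_1}$, such that after a rotation*
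$$
\sum_{i\in I}|x_i-HT^+f_i|^2=o(nd).
$$

**Proof.** Put $\bar F=F_k/\sqrt{|I_k|}$ and $B=U_{I_k}\Sigma/\sqrt{|I_k|}$. Let $P_k$ project onto the left singular vectors of $\bar F$ with squared singular value at least $c/2$. This projector does not depend on the rotation.

Regularity and the Powers–Størmer inequality give $\bar F\approx ST^{1/2}$ for an isometry $S$. The nonzero singular values of $ST^{1/2}$ are at least $\sqrt c$, so $P_k\approx S\Pi_aS^\top$. Also $\|\bar F^\top B-H\|_*=o(d)$ and $\|B\|\le C$, so $T^{1/2}S^\top B\approx H$. It follows that $P_kB\approx\bar FT^+H$.

Let $P=\bigoplus_kP_k$. We have shown that $P\bar U\Sigma$, and hence also $P\bar U\Sigma\Pi_a$, is $\approx$ the matrix with rows $HT^+f_i/\sqrt{n_1}$. By (4.5), we can estimate
$$
P\bar M\bar M^\top P\approx(P\bar U\Sigma\Pi_a)(P\bar U\Sigma\Pi_a)^\top.
$$
Among positive semidefinite matrices of rank at most $r_a$ and norm at most $\kappa^2$, let $XX^\top/n_1$ be nearest to this estimate in Frobenius norm. Now apply (4.2). ∎

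Given a profile $q$, define $\lambda$, $t$ and a new profile $q'$ by
$$
\lambda=\sigma^2+\int(1-q)\,d\nu,\qquad \frac\lambda t+\int\frac{q\,d\nu}{s^2q+t}=\alpha_1,\qquad q'=\frac{s^2q}{s^2q+t}. \tag{4.6}
$$
The middle equation has a unique positive solution, and can be rewritten as
$$
\alpha_1t=\sigma^2+\int(1-qq')\,d\nu. \tag{4.7}
$$

**Lemma 6.** *If $q$ is attainable on the columns, then $q'$ is attainable on the rows, along with an estimator of risk $\alpha_1t-\sigma^2+o(1)$. If $(q,\mu,\rho)$ is attainable on the columns, then $(q',\mu',\rho')$ is attainable on the rows, where*
$$
\mu'=\Sigma\mu/\sqrt t,\qquad \rho'=\rho+\mu'^2. \tag{4.8}
$$
*The update of $W$ does not depend on $F_0$, $\mu$ or $\rho$.*

**Proof.** It suffices to treat the extended task, since we may take $W=0$.

*The algorithm.* Let $\theta$ belong to the given algorithm. The new algorithm uses $\theta/4$ in its place. Split the data into a main sample of rate $(1-\theta)p$ and two fresh samples of rate $\theta p/4$. Split $I$ into $K=\lceil4/\theta\rceil$ groups.

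For each $k$, run the given algorithm on the main sample in $(I\setminus I_k)\times J$, obtaining $X$ and $W$. For $i\in I_k$, let $y$ list the entries of the main sample in row $i$. Let $\mathsf V,\mathsf X,\mathsf W$ have rows $\Sigma v_j/\sqrt d$, $x_j/\sqrt d$, $w_j/\sqrt d$, where $j$ runs over the positions of those entries. Thus $y=\mathsf Vu_i+\sigma z_i$. Set
$$
\Theta=(\mathsf X\mathsf X^\top+\lambda\,\mathrm{Id})^{-1},\qquad f_i=\mathsf X^\top\Theta y.
$$
Let row $i$ of the new matrix $W$ be $\sqrt{t/d}\sum_j(\Theta y)_jW_{j\cdot}$, so that $w_i'=\sqrt t\,\mathsf W^\top\Theta y$. Finally, merge the vectors $f_i$ by Lemma 5.

Rotating $X$ only rotates the $f_i$, so we work in the rotation that makes the input regular. Write
$$
(\Sigma u_i,f_i,w_i')=\Phi(D)\binom{u_i}{z_i},\qquad D=[\mathsf V,\mathsf X,\mathsf W].
$$
The input is measurable with respect to the $\sigma$-field $\mathcal F$ of Lemma 3(ii) for $I'=I_k$. We will verify (4.3) with
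$$
\Gamma'=\begin{pmatrix}\Sigma^2&\Sigma Q'&\Sigma\mu'\\ \Sigma Q'&Q'&0\\ \Sigma\mu'&0&\rho'\end{pmatrix}.
$$
Lemma 5, with $T=Q'$ and $H=\Sigma Q'$, then gives the covariance $\Gamma(q',\mu',\rho')$.

*A Gaussian design.* First let the design be a matrix $D'$ with $N=\lfloor\alpha_1d\rfloor$ independent rows of law $\mathcal N(0,\Gamma(q,\mu,\rho)/d)$, and let $u,z$ be standard Gaussian. Put $\zeta=d^{-1}\operatorname{tr}\Theta$ and $b_l=s_l^2q(s_l)$. For each of the $O(d)$ nonzero columns of $\mathsf X$, the Sherman–Morrison formula gives
$$
(\mathsf X^\top\Theta\mathsf X)_{ll}=\frac{b_l\zeta}{1+b_l\zeta}+o(1).
$$
Since $\operatorname{tr}\mathsf X^\top\Theta\mathsf X+\lambda\operatorname{tr}\Theta=N$, equation (4.6) forces $\zeta\to1/t$. The matrix $\mathbb E\,\mathsf X^\top\Theta\mathsf X$ is diagonal by sign symmetry, so it is within $o(d)$ of $Q'$ in nuclear norm.

Write $y=\mathsf Xu+e$, where $e=(\mathsf V-\mathsf X)u+\sigma z$. The pair $(\mathsf V-\mathsf X,\mathsf W)$ is independent of $\mathsf X$. Hence
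$$
\mathbb E[yu^\top\mid\mathsf X]=\mathsf X,\qquad \mathbb E[yy^\top\mid\mathsf X]=\mathsf X\mathsf X^\top+(\lambda+o(1))\,\mathrm{Id}.
$$
So $\mathbb Eff^\top$ and $\mathbb Efu^\top$ are both within $o(d)$ of $Q'$.

Given $u$, the entries of $e$ have variance $\lambda_u=\lambda+o(1)$. Gaussian regression gives
$$
\mathsf W=\frac{e(\Sigma\mu u)^\top}{d\lambda_u}+\mathsf W^\circ,
$$
where $\mathsf W^\circ$ is conditionally independent of $(e,\mathsf X)$. The covariance of its rows differs from $\rho/d$ by a matrix of rank one and norm $O(1/d)$. Since $e^\top\Theta y/d\to\lambda/t$ and $|\Theta y|^2/d\to1/t$, we obtain
$$
w'\approx\mu'u+\rho^{1/2}g,
$$
with $g$ standard Gaussian and independent of $(u,f)$. As $\mu'Q'=0$, this proves
$$
\|\mathbb E\,\Phi(D')\Phi(D')^\top-\Gamma'\|_*=o(d). \tag{4.9}
$$

*The actual design.* Condition on $\mathcal F$. By F3, $\mathbb E[\|\Phi(D)\|_F^2\mid\mathcal F]\le Cd(1+\operatorname{dev})$, where dev is the deviation of the input. We may therefore discard the event that dev is not small, and treat the input as a fixed family with $\operatorname{dev}=o(1)$. Take $D'$ independent of $D$.

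For a fixed $h$ and matrices $\|A_j\|\le1$, put
$$
\Psi(D)=\operatorname{tr}(A_1R\cdots A_hR),\qquad R=(\mathrm{Id}+D^\top D)^{-1}.
$$
Adding a row $\xi$ subtracts $R\xi\xi^\top R/(1+\xi^\top R\xi)$ from $R$. The resulting increment of $\Psi$ is bounded by $h$. It is also a fixed polynomial in $(1+\xi^\top R\xi)^{-1}$ and finitely many forms $\xi^\top B\xi$, where $\|B\|\le1$ and $B$ does not involve $\xi$.

Order the rows of $D$ at random, and exchange them for those of $D'$ one at a time, starting from the last. Given the earlier rows, the index of the current row is uniform on at least half of $J$. By regularity, each form is within $o(1)$ of $d^{-1}\operatorname{tr}B\Gamma(q,\mu,\rho)$, and the same is true for the Gaussian row. So each exchange changes $\Psi$ by $o(1)$ in expected absolute value. The numbers of rows differ by $o(d)$, and therefore
$$
\mathbb E|\Psi(D)-\Psi(D')|=o(d)\quad\text{uniformly in the }A_j. \tag{4.10}
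$$

Choose a constant $L$ with $\|D'\|^2\le L$ outside an event of probability $e^{-cd}$. Let $D_0$ be $D$ with its singular values capped at $\sqrt L$. Then $D_0^\top D_0$ is a continuous function of $R$ that vanishes at $1$, and it has rank $O(d)$. By polynomial approximation, (4.10) holds with $D_0^\top D_0$ in place of $R$.

In particular, $\mathbb E\|D_0\|_F^2=\mathbb E\|D'\|_F^2+o(d)$. Regularity gives the same value for $\mathbb E\|D\|_F^2$, and so $D\approx D_0$.

The resolvent identity and the bound $\|\Theta\mathsf X\|\le\lambda^{-1/2}$ give $\|\Theta-\Theta_0\|_F\le C\|D-D_0\|_F$. Also,
$$
D^\top\Theta\mathsf V-D_0^\top\Theta_0\mathsf V_0=(D-D_0)^\top\Theta\mathsf V+D_0^\top(\Theta-\Theta_0)\mathsf V+D_0^\top\Theta_0(\mathsf V-\mathsf V_0).
$$
The same identity holds with $\sigma\,\mathrm{Id}$ in place of $\mathsf V$ and $\mathsf V_0$. Since $\|\mathsf V\|\le C$ by F3, we get $\Phi(D)\approx\Phi_0:=\Phi(D_0)$.

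The first condition in (4.3) holds because $\|\Phi_0\|\le C$ and $\|\Phi_0\|_F^2\le Cd$. For the second, approximate $\Theta_0$ uniformly by a polynomial in $\mathsf X_0\mathsf X_0^\top$. This changes $\Phi_0\Phi_0^\top$ by an arbitrarily small multiple of $d$ in nuclear norm. It also turns $\Phi_0\Phi_0^\top$ into a polynomial in $D_0^\top D_0$ and fixed bounded matrices. By (4.10),
$$
\mathbb E\big|\operatorname{tr}A\big(\Phi_0\Phi_0^\top-\Phi(D')\Phi(D')^\top\big)\big|=o(d)
$$
uniformly in $\|A\|\le1$. Jensen's inequality over $D'$, together with (4.9), completes the proof of (4.3).

*The estimator.* For $i\in I_k$, put $\hat M_{ij}=f_i^\top x_j/\sqrt d$, using the matrix $X$ computed for group $k$. We have $X^\top X/|J|\approx\Sigma^2Q$ and $\Sigma V_J^\top X/|J|\approx\Sigma^2Q$, and both matrices have bounded norm. Combine this with the regularity of $(\Sigma u_i,f_i)$. After division by $d|I_k||J|$, the quantities
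$$
\|U_{I_k}\Sigma V_J^\top\|_F^2,\qquad \operatorname{tr}\big[(F_k^\top U_{I_k})(\Sigma V_J^\top X)\big],\qquad \operatorname{tr}\big[(F_k^\top F_k)(X^\top X)\big]
$$
tend to $\int d\nu$, $\int qq'\,d\nu$ and $\int qq'\,d\nu$. The risk therefore tends to $\int(1-qq')\,d\nu$, and (4.7) finishes the proof. ∎

### E. Starting the iteration

Say that a threshold $a$ is *reachable at $\alpha$* if the following task is attainable for some constant $L$. The output is a subspace of $\mathbb R^J$ of dimension $O(d)$, where this implied constant may depend on the tolerance. The error is
$$
\min_F\ d^{-1}\|\Sigma\bar V^\top F-\Pi_a\|_F^2,
$$
over matrices $F=F\Pi_a$ with columns in the subspace and $\|F\|\le L$. Every $a>\kappa$ is reachable, since then $\Pi_a=0$.

**Lemma 7.** *If $a$ is reachable at $\alpha$, then some profile above $a$ is attainable on the rows at $\alpha$.*

**Proof.** *Finding a suitable $F$.* Let $X$ be an orthonormal basis of the subspace, and put $H=\Sigma\bar V^\top X$. Approximate the indicator of $\{s>a\}$ in $L^2(\nu)$ by a polynomial in $s^2$, and then take $\theta$ small. By (4.5), we can compute positive semidefinite matrices
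$$
B_1\approx H^\top\Pi_aH,\qquad B_0\approx H^\top(\mathrm{Id}-\Pi_a)H.
$$
By assumption, some $A_*$ with $\|A_*\|\le L$ has $HA_*\approx\Pi_a$. Put $B=B_1-\Lambda B_0$, where $\Lambda\to\infty$ so slowly, as $\delta\to0$, that $A_*^\top BA_*\approx\Pi_a$.

Then $B$ has at least $\operatorname{rank}\Pi_a-o(d)$ eigenvalues above $1/(2L^2)$. It has at most $\operatorname{rank}\Pi_a+o(d)$ of them, because $B\preceq B_1$. Let $A_0$ hold the corresponding eigenvectors, keeping at most $r_a$, and put
$$
A=A_0(A_0^\top B_1A_0)^{-1/2}.
$$
We have $\|A\|\le2L$, $A^\top B_1A=\mathrm{Id}$ and $A^\top B_0A\preceq\Lambda^{-1}\mathrm{Id}$. So, up to $\approx$, the columns of $HA$ form an orthonormal basis of the range of $\Pi_a$.

Thus $F=XA$ is computable and $\|F\|\le2L$. After a rotation, $\Sigma\bar V^\top F\approx\Pi_a$, and the projector $\Pi'$ onto the columns of $F$ that are not padding satisfies $\Pi'\approx\Pi_a$.

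Set to zero every row of $\sqrt{n_2}F$ whose squared length exceeds $d^{1.1}$. There are $o(n)$ such rows, so by F1 the properties above persist.

*Making the family regular.* Use the groups of Lemma 6, computing $F$ without the group at hand. For a row $i$ in that group, let $\mathsf F$ hold the sampled rows of $\sqrt{n_2/d}\,F$. With $\tau_\infty=\sigma^2+\nu[0,\kappa]$, output
$$
f_i=\mathsf F^\top y+g_i,\qquad g_i\sim\mathcal N\big(0,\ \alpha_1\tau_\infty(4L^2\Pi'-F^\top F)\big).
$$
We apply Lemma 3(ii) with $\Phi_0=\Phi$. Put $G=\mathsf F^\top\mathsf V$. The blocks of $\Phi\Phi^\top$ are
$$
\Sigma^2,\qquad G\Sigma,\qquad GG^\top+\sigma^2\mathsf F^\top\mathsf F+\operatorname{Cov}(g_i).
$$
Averaging over the sample of row $i$ gives $\mathbb EG\approx\alpha_1\Pi_a$. By F1 it also gives, up to $o(d)$ in nuclear norm,
$$
\mathbb E\big[GG^\top+\sigma^2\mathsf F^\top\mathsf F\big]=(\mathbb EG)(\mathbb EG)^\top+\alpha_1\tau_\infty F^\top F.
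$$
So the mean of $\Phi\Phi^\top$ has the form in Lemma 5, with $H=\alpha_1\Sigma\Pi_a$ and $T=(\alpha_1^2+4L^2\alpha_1\tau_\infty)\Pi_a$.

Changing whether $(i,j)$ is sampled changes $\Phi\Phi^\top$ in nuclear norm by at most
$$
C\big(d^{0.1}+d^{0.05}\,|G\Sigma v_j|/\sqrt d\,\big).
$$
We have $\sum_j|G\Sigma v_j|^2\le Cn\|G\|_F^2$ and $\mathbb E\|G\|_F^2\le Cd$. The Efron–Stein inequality therefore gives $\operatorname{Var}(\operatorname{tr}A\Phi\Phi^\top)\le Cd^{1.2}$ for $\|A\|\le1$.

Finally, F3 gives $\|\Phi\Phi^\top\|_F\le C(\sqrt d+\|\mathsf F^\top\mathsf F\|_F)$, and $\mathbb E\|\mathsf F^\top\mathsf F\|_F^2\le Cd^{1.1}$. This proves (4.3). Lemma 5 now yields the profile equal to $\alpha_1/(\alpha_1+4L^2\tau_\infty)$ above $a$. ∎

Starting from this profile, apply Lemma 6 alternately to columns and rows. We obtain attainable profiles $q^{(k)}$ and risks $\tau^{(k)}-\sigma^2$, where
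$$
\tau^{(k)}=\sigma^2+\int\big(1-q^{(k)}q^{(k+1)}\big)\,d\nu,\qquad \frac1{q^{(k+1)}}=1+\frac{\tau^{(k)}}{\alpha^{(k)}s^2\,q^{(k)}}\quad(s>a), \tag{4.11}
$$
and $\alpha^{(k)}$ alternates between $\alpha_2$ and $\alpha_1$.

**Lemma 8.** *We have $\limsup_k\tau^{(k)}\le\tau_a(\alpha)$. For $s>a$ and $x=\alpha s^2/\tau_a(\alpha)$, the row profiles have lower limit at least $q_1(x)$, and the column profiles at least $q_2(x)$.*

**Proof.** Let $\bar\tau=\limsup\tau^{(k)}$ and $\bar x=\alpha s^2/\bar\tau$. Two steps of (4.11) form an affine map of $1/q$, which increases with the two values of $\tau$. When both values equal $\bar\tau$, its slope is $\bar x^{-2}$. If $\bar x>1$, its fixed point is $1/q_1(\bar x)$ for rows and $1/q_2(\bar x)$ for columns.

So the lower limits are at least $q_1(\bar x)$ and $q_2(\bar x)$, which is trivially true also for $\bar x\le1$. By Fatou's lemma, $\bar\tau$ is at most the right side of (4.1) evaluated at $\bar\tau$. Dividing by $\bar\tau$ and using (2.2) gives $\bar\tau\le\tau_a(\alpha)$. ∎

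### F. Finding new factors

**Lemma 9.** *Let $a$ be reachable at $\alpha$, and let $b<a$ be a threshold with $\alpha b^2>\tau_a(\alpha)$. Then $b$ is reachable at every $\alpha'>\alpha$.*

**Proof.** By Lemma 8, there is $\chi>1$ such that $\tau^{(k)}\le\alpha b^2/\chi$ from some column step onward. From that step on, the two-step map in (4.11) is a contraction. So the profiles are bounded below on $(a,\kappa]$, uniformly in $k$.

At that step, let $W$ be the identity on $J$. Put $\Pi=\Pi_b-\Pi_a$. We use two test matrices.

- The first is $F_0=V\Pi$, for which $\mu=\rho=\Pi$. The extended family is regular because $\Pi v_j$ is a bounded linear function of $\Sigma v_j$.
- The second is an independent Gaussian matrix with $\lceil d\rceil$ nonzero columns. Here $\mu=0$ and $\rho$ is a projector. The extended family is regular by Lemma 3(i).

Run $2k$ further steps. By (4.8), the second test keeps its $\rho$, which shows that $\mathbb E\|W\|_F^2\le Cn$.

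For the first test, two steps multiply each nonzero entry of $\mu$ by at least $\chi$. One step multiplies it by a factor bounded above and below. At the end, therefore, $\mu\succeq\chi^k\Pi$ and $\rho\preceq C\mu^2$. Put
$$
F_1=W\bar V\Pi(\Sigma\mu)^+,\qquad F_2=n_2^{-1/2}X(\Sigma^2Q)^+,
$$
with $X$ in its correct rotation. By regularity, capping the singular values of $F_1$ at a constant gives a matrix $F_1'\approx F_1$. Moreover, $F=F_1'+F_2$ satisfies
$$
F=F\Pi_b,\qquad \|F\|\le L,\qquad \Sigma\bar V^\top F\approx\Pi_b.
$$
The constants $C$ and $L$ do not depend on $k$.

Let $P$ project onto the span of the columns of $X$ and the top $\lceil\gamma n\rceil$ left singular vectors of $W$. Then $\|(\mathrm{Id}-P)W\|^2\le\|W\|_F^2/(\gamma n)$, and so
$$
\mathbb E\|(\mathrm{Id}-P)F\|_F^2\le C\gamma^{-1}\chi^{-2k}d+o(d).
$$

Apply the transposed Lemma 4 to $P$, obtaining $P'$. For small $\gamma$, the gap between $\alpha$ and $\alpha'$ supplies the fresh samples. Put $\Delta=P-P'$. By F4,
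$$
\|\Sigma\bar V^\top\Delta F\|_F^2\le2\langle\Delta\bar M^\top\bar M\Delta,\,FF^\top\rangle\le C\sqrt d\,\|\Delta\bar M^\top\bar M\Delta\|_F .
$$
Combining these bounds,
$$
d^{-1}\,\mathbb E\|\Sigma\bar V^\top P'F-\Pi_b\|_F^2\le C\big(\gamma^{1/10}+\gamma^{-1}\chi^{-2k}\big)+o(1).
$$
Choose $\gamma$ small, then $k$ large, then the tolerance small. The range of $P'$ is the required subspace. ∎

### G. The upper bound

Fix $\alpha$. Let $a_*$ be the infimum of the thresholds that are reachable at some $\alpha'<\alpha$. We claim that
$$
\alpha a_*^2\le\tau(\alpha). \tag{4.12}
$$
Suppose not. At $\tau=\alpha a_*^2$, the right side of (4.1) is the same for $a=a_*$ as for $a=0$, because $\psi=1$ on $[0,1]$. It is therefore less than $\tau$, which gives $\tau_{a_*}(\alpha)<\alpha a_*^2$.

Now $\tau_a(\alpha')\to\tau_{a_*}(\alpha)$ as $a\downarrow a_*$ and $\alpha'\uparrow\alpha$. So we can find $\alpha'<\alpha$, a threshold $a$ reachable at $\alpha'$, and a threshold $b<a_*$ with $\alpha'b^2>\tau_a(\alpha')$. Lemma 9 then contradicts the definition of $a_*$.

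By (4.12), $\tau_{a_*}(\alpha)=\tau(\alpha)$. Apply Lemmas 6–8 with a reachable $a$ close to $a_*$. For every $\alpha$ and $\nu$, this gives algorithms whose risk is arbitrarily close to $\tau(\alpha)-\sigma^2$.

It remains to remove the knowledge of $\nu$ at $\alpha=1$. The measures on $[0,\kappa]$ of mass at most $\kappa^2$ form a compact set, on which $\tau(1)$ is continuous. For each $\nu$, take an algorithm whose excess risk is at most $\eta/3$ along every sequence $\nu_n\to\nu$. Its excess risk is then at most $\eta/2$ on a neighborhood of $\nu$, for all large $n$. Finitely many such neighborhoods cover the set.

Run these finitely many algorithms, reserving an independent sample of small fixed relative rate. Clip the entries of each estimate at $\pm\log n$, and project it onto the Frobenius ball of radius $\kappa n$. Neither operation increases the error. Return the estimate with the least squared residual on the reserved sample.

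By Chebyshev's inequality, the normalized residual of an estimate $\hat M$ is $n^{-2}\|Y-\hat M\|_F^2+o(1)$. Also $\langle Z,M-\hat M\rangle=o(n^2)$, because $\hat M$ involves only $o(n^2)$ entries of $Z$. The residual thus equals the loss plus $\sigma^2+o(1)$, and the selection costs $o(1)$. This proves part (b).

### H. The lower bound

Let $I_n(\alpha)$ be the mutual information between $M$ and the data, divided by $nd$. Let $e_n(\alpha)$ be the minimum mean squared error of an entry, given the observations at the other positions. The optimal risk lies between $(1-p)e_n$ and $e_n$. By the upper bound,
$$
\limsup_n e_n(\alpha)\le\tau(\alpha)-\sigma^2. \tag{4.13}
$$

The derivative of the mutual information in $p$ is the sum, over positions, of the information gained by observing that position. Since the Gaussian law maximizes entropy at a given variance,
$$
I_n'(\alpha)\le\tfrac12\log\big(1+e_n(\alpha)/\sigma^2\big). \tag{4.14}
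$$
We will prove that for every $\alpha$,
$$
\liminf_n I_n(\alpha)\ \ge\ \mathcal I(\alpha):=\frac12\int_0^\alpha\log\frac{\tau(\alpha')}{\sigma^2}\,d\alpha'. \tag{4.15}
$$
Since $e_n\le\kappa^2$, (4.13)–(4.15) force $e_n\to\tau-\sigma^2$ in $L^1$ on bounded intervals. The functions $e_n$ are monotone and the limit is continuous, so the convergence is pointwise. This will prove part (a).

*Reduction to a spectrum with a gap.* Let $\xi_0,\xi_1$ be square-integrable random vectors in $\mathbb R^N$, and put $\xi_t=(1-t)\xi_0+t\xi_1$. The gradient formula of Palomar and Verdú [26] gives
$$
\frac d{dt}I(\xi_t;\xi_t+\sigma z)=\sigma^{-2}\,\mathbb E\big\langle\xi_t-\mathbb E[\xi_t\mid\xi_t+\sigma z],\ \xi_1-\xi_0\big\rangle.
$$
The estimation error has second moment at most $N\sigma^2$. Hence
$$
|I(\xi_1;\xi_1+\sigma z)-I(\xi_0;\xi_0+\sigma z)|\le\sigma^{-1}\big(N\,\mathbb E|\xi_1-\xi_0|^2\big)^{1/2}. \tag{4.16}
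$$

Choose $\epsilon_n\to0$ so slowly that $\nu_n[0,\epsilon_n]\to\nu_0:=\nu\{0\}$. For a small threshold $s_0$, set to zero every $s_l\in(\epsilon_n,s_0]$. By (4.16), applied given $\Omega$, this changes $I_n(\alpha)$ by at most $C\,\nu((0,s_0])^{1/2}+o(1)$. This change, and the change in $\mathcal I(\alpha)$, vanish as $s_0\to0$.

So we may assume that every $s_l$ is either *large*, meaning $s_l>s_0$, or *small*, meaning $s_l\le\epsilon_n$. By (4.13) and (4.14), for $A>\alpha$,
$$
\limsup_n\,[I_n(A)-I_n(\alpha)]\le\mathcal I(A)-\mathcal I(\alpha).
$$
It therefore suffices to show that $\liminf_n I_n(A)\ge\mathcal I(A)-O(1/A)$ as $A\to\infty$.

*The value of $\mathcal I(A)$.* Put $\phi(x)=\frac12\int_0^x\psi$. For $x\ge1$,
$$
\phi(x)=\phi_0(x)+\frac1{2x},\qquad \phi_0=\frac1{2\beta}\log\frac1{1-q_1}+\frac\beta2\log\frac1{1-q_2}.
$$
Indeed, both sides equal $1/2$ at $x=1$. With $b=\beta+1/\beta$, both have derivative $(bx^3+3x^2-1)/[2x^2(x^2+bx+1)]$.

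Next, with $\tau=\tau(\alpha)$,
$$
\mathcal I(\alpha)=\int\frac{\phi(\alpha s^2/\tau)}{s^2}\,d\nu+\frac\alpha2\Big(\log\frac\tau{\sigma^2}-1+\frac{\sigma^2}\tau\Big),
$$
where the integrand equals $\alpha/(2\tau)$ at $s=0$. To check this, note that the right side vanishes at $\alpha=0$ and that $\tau(\alpha)$ is locally Lipschitz. By (4.1), the partial derivative in $\tau$ is zero, and the partial derivative in $\alpha$ is $\frac12\log(\tau/\sigma^2)$.

The gap and (2.2) give $\tau(A)=\sigma^2+\nu_0+O(1/A)$. Consequently,
$$
\mathcal I(A)=\int_{s>0}\frac{\phi_0(As^2/\tau(A))}{s^2}\,d\nu+\frac A2\log\Big(1+\frac{\nu_0}{\sigma^2}\Big)+O(1/A). \tag{4.17}
$$

*The information at $A$.* Obtain $U$ and $V$ from independent standard Gaussian matrices $G$ and $H$ by the Gram–Schmidt process, taking the large coordinates first. Each column moves by expected squared length $O(r)=o(n)$. Let $G_1,H_1$ hold the large coordinates and $G_2$ the small coordinates of $G$. Write $\mathcal D$ for the data. Independence and the chain rule give
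$$
nd\,I_n(A)\ge I(G_1;\mathcal D)+I(H_1;\mathcal D)+I(G_2;\mathcal D\mid G_1,H). \tag{4.18}
$$

In the last term, (4.16) lets us replace the small columns of $U$ by $G_2$, at a cost of $o(nd)$. The rows then form independent Gaussian channels. The signal in row $i$ has covariance $d^{-1}V_{\Omega_i}\Sigma_2^2V_{\Omega_i}^\top$, where $\Sigma_2$ is the small part of $\Sigma$. Since $\|\Sigma_2\|\to0$ and $|\Omega_i|=O(d)$, this covariance is $\nu_0\,\mathrm{Id}+o(1)$ in spectral norm. So the last term of (4.18), divided by $nd$, tends to $\frac A2\log(1+\nu_0/\sigma^2)$.

For the other two terms, take $A$ large. By (4.12), some threshold $a<s_0$ is reachable, and $\tau_a(A)=\tau(A)$ because of the gap. Let $q$ be a column profile from (4.11), with output $X$ on the full matrix and rotation $O$. Put $\hat H=XO(\Sigma\Pi_a)^+$. Regularity gives
$$
\sum_{l\text{ large}}\frac{\mathbb E|H_{\cdot l}-\hat H_{\cdot l}|^2}{1-q(s_l)}=n_2\operatorname{rank}\Pi_a+o(nd). \tag{4.19}
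$$

Only an $O(d)\times O(d)$ block of $O$ enters $\hat H$. Round this block to a $\delta$-net in spectral norm, which preserves (4.19). Revealing the net point adds at most $Cd^2\log(C/\delta)=o(nd)$ to the information.

Now bound the entropy of $H_1$ given $\hat H$ by its cross-entropy with the Gaussian law of mean $\hat H$ and variances $1-q(s_l)$. With (4.19), this yields
$$
I(H_1;\mathcal D)\ge\frac{n_2}2\sum_{l\text{ large}}\log\frac1{1-q(s_l)}-o(nd).
$$
The same argument applies to $G_1$, with $n_1$ and a row profile. Let the number of iterations grow, and use Lemma 8, Fatou's lemma, $n_1/n\to1/\beta$ and $n_2/n\to\beta$. The first two terms of (4.18), divided by $nd$, then have lower limit at least the integral in (4.17). This proves (4.15), and with it Theorem 1. ∎

## V. Comparison with an Oracle

We can now say how far the benchmark $\sigma^2\mathrm{df}/m$ of [1] is from the truth.

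**Corollary 10.** *In the setting of Theorem 1, suppose $\mathrm{df}/m\to\epsilon\in(0,\infty)$.*

*(i) If $\epsilon<1$, then for all singular values obeying (3.1), the algorithm has risk at most*
$$
\frac{\sigma^2\,\mathrm{df}}{m-\mathrm{df}}+\eta+o(1).
$$

*(ii) Let all $s_l$ equal $s$. As $s\to\infty$, the limiting optimal risk tends to $\sigma^2\epsilon/(1-\epsilon)$ if $\epsilon<1$, and to infinity if $\epsilon\ge1$.*

**Proof.** With $x_l=s_l^2/(\sigma^2+\mathcal R)$, equation (3.2) reads
$$
\frac{\mathcal R}{\sigma^2+\mathcal R}=\frac1d\sum_l x_l\psi(x_l).
$$
By (2.2), the right side is at most $r(\beta+1/\beta)/d$, which tends to $\epsilon$. This proves (i). In (ii), if $\mathcal R$ stays bounded along a sequence $s\to\infty$, then $x_l\to\infty$ and the right side tends to $\epsilon$. This determines the limit when $\epsilon<1$, and is impossible when $\epsilon\ge1$. ∎

Thus the root mean squared error exceeds the benchmark by a factor of at most $(1-\mathrm{df}/m)^{-1/2}$, and this factor is sharp for strong signals. It tends to one as the oversampling grows.

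The formula is especially simple for the kind of matrix used in the experiments of [1]. Let $M=M_LM_R^\top/\sqrt r$, where $M_L,M_R$ are $n\times r$ standard Gaussian matrices and $\log n\ll r\ll n$. Observe $m=hnr$ entries on average. Given its singular values, $M$ follows our model, with $s_l^2=h+o(1)$. Solving (3.2) gives
$$
\mathcal R\to1-q^2,\qquad q=\Big(\frac{h-\sqrt{(h-2)^2+4\sigma^2}}2\Big)_+ . \tag{5.1}
$$
This solves the equations predicted in [14]. In particular, one can asymptotically beat the zero estimator exactly when $h>1+\sigma^2$. The table evaluates (5.1) at $\sigma=0.1$; it does not report a simulation.

| $m/\mathrm{df}$ | 0.75 | 1 | 1.5 | 2 | 5 |
|---|---|---|---|---|---|
| Optimal RMS error | .877 | .436 | .140 | .100 | .050 |
| $\sigma\sqrt{\mathrm{df}/m}$ | .115 | .100 | .082 | .071 | .045 |

## VI. Discussion

For random singular vectors and sublinear rank, one scalar equation gives the optimal error of noisy matrix completion, and polynomial time suffices to approach it. The proof also identifies the mutual information, since (4.13)–(4.15) show that $I_n(\alpha)\to\mathcal I(\alpha)$.

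On the statistical side, the theorem concerns Gaussian noise at a fixed signal-to-noise ratio. It does not cover noise that vanishes with $n$, or rank proportional to the dimension. It would also be useful to know which deterministic incoherence conditions give the same formula.

On the computational side, the constant in our running time is very large, because every level of the recursion branches into many subproblems. Proving that a practical method, such as plain alternating ridge regression or the message-passing algorithms of [14], [15], attains (3.2) remains open.

## References

[1] E. J. Candès and Y. Plan, "Matrix completion with noise," *Proc. IEEE* 98, 2010.

[2] E. J. Candès and B. Recht, "Exact matrix completion via convex optimization," *Found. Comput. Math.* 9, 2009.

[3] E. J. Candès and T. Tao, "The power of convex relaxation: Near-optimal matrix completion," *IEEE Trans. Inform. Theory* 56, 2010.

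[4] H. Yan, Y. Cao, Y. Tong, Q. Zhang, C. Lu, X. Hu and B. Zhou, "Achieving order-optimal matrix completion via nuclear norm minimization," arXiv:2612.05894.

[5] E. Hariri, "Optimal matrix completion," arXiv:2611.40571.

[6] R. H. Keshavan, A. Montanari and S. Oh, "Matrix completion from noisy entries," *J. Mach. Learn. Res.* 11, 2010.

[7] V. Koltchinskii, K. Lounici and A. B. Tsybakov, "Nuclear-norm penalization and optimal rates for noisy low-rank matrix completion," *Ann. Statist.* 39, 2011.

[8] S. Negahban and M. J. Wainwright, "Restricted strong convexity and weighted matrix completion: Optimal bounds with noise," *J. Mach. Learn. Res.* 13, 2012.

[9] Y. Chen, Y. Chi, J. Fan, C. Ma and Y. Yan, "Noisy matrix completion: Understanding statistical guarantees for convex relaxation via nonconvex optimization," *SIAM J. Optim.* 30, 2020.

[10] F. Benaych-Georges and R. R. Nadakuditi, "The singular values and vectors of low rank perturbations of large rectangular random matrices," *J. Multivariate Anal.* 111, 2012.

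[11] M. Gavish and D. L. Donoho, "Optimal shrinkage of singular values," *IEEE Trans. Inform. Theory* 63, 2017.

[12] L. Miolane, "Fundamental limits of low-rank matrix estimation: The non-symmetric case," arXiv:1702.00473.

[13] C. Bordenave, S. Coste and R. R. Nadakuditi, "Detection thresholds in very sparse matrix completion," *Found. Comput. Math.* 23, 2023.

[14] Y. Kabashima, F. Krzakala, M. Mézard, A. Sakata and L. Zdeborová, "Phase transitions and sample complexity in Bayes-optimal matrix factorization," *IEEE Trans. Inform. Theory* 62, 2016.

[15] J. T. Parker, P. Schniter and V. Cevher, "Bilinear generalized approximate message passing," *IEEE Trans. Signal Process.* 62, 2014.

[16] E. Romanov and M. Gavish, "Near-optimal matrix recovery from random linear measurements," *Proc. Natl. Acad. Sci. USA* 115, 2018.

[17] Y. Xu, A. Maillard, L. Zdeborová and F. Krzakala, "Fundamental limits of matrix sensing: Exact asymptotics, universality, and applications," *COLT*, 2025.

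[18] P. Jain, P. Netrapalli and S. Sanghavi, "Low-rank matrix completion using alternating minimization," *STOC*, 2013.

[19] V. Chernozhukov et al., "Double/debiased machine learning for treatment and structural parameters," *Econom. J.* 21, 2018.

[20] S. B. Hopkins and D. Steurer, "Efficient Bayesian estimation from few samples: Community detection and related problems," *FOCS*, 2017.

[21] P. Yaskov, "The universality principle for spectral distributions of sample covariance matrices," preprint, 2014.

[22] Y. Deshpande and A. Montanari, "Information-theoretically optimal sparse PCA," *ISIT*, 2014.

[23] G. Reeves and H. D. Pfister, "The replica-symmetric prediction for compressed sensing with Gaussian matrices is exact," arXiv:1607.02524.

[24] R. T. Powers and E. Størmer, "Free states of the canonical anticommutation relations," *Comm. Math. Phys.* 16, 1970.

[25] S. Boucheron, G. Lugosi and P. Massart, *Concentration Inequalities*, Oxford University Press, 2013.

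[26] D. P. Palomar and S. Verdú, "Gradient of mutual information in linear vector Gaussian channels," *IEEE Trans. Inform. Theory* 52, 2006.
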